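\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\fix}{\mathrm{Fix}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}
\title{A Brill--Noether existence theorem for real Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a logarithmic error, the degrees in which every real algebraic curve of genus $g$ carries a real linear series of dimension $r$. If the series is required to have odd degree on exactly $w$ given ovals, the threshold is $\frac{rg+w}{r+1}+O_r(\log g)$, whatever the topological type of the curve. Every real curve has a non-constant real meromorphic function of degree at most $\frac g2+3\log_2g+4$, and a general curve with real points has a real plane equation of degree $\frac{2g}{3}+O(\log g)$. The leading terms are best possible.
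\end{abstract}
\maketitle

\section{Introduction}

To give a smooth projective curve over $\R$ is to give a compact Riemann surface $S$ together with an anticonformal involution $\sigma$. The real points of the curve are the fixed points of $\sigma$, and they form disjoint circles called \textit{ovals}. We call $(S,\sigma)$ a \textit{real Riemann surface}, even when there are no ovals. Real equations for the curve come from maps to a projective space $\PP^r$ which carry $\sigma$ to complex conjugation. Such maps come in turn from $\sigma$-invariant divisors $D$ with $h^0(D)\geq r+1$.

Costa and Parlier \cite{CP} showed how to recognize, from its hyperbolic geometry, a surface which admits real equations with real solutions. This article is about the question which comes next: how small can the degree of the real equations be? Over $\C$ the answer is the Brill--Noether theorem. Every surface of genus $g$ has a divisor of degree $d$ with $h^0\geq r+1$ when $d\geq\frac{rg}{r+1}+r$ (\cite{Ke}, \cite{KL}), and a general surface has none of smaller degree \cite{GH}. Over $\R$ the existence statement is false: a canonical curve of genus $4$ on an ellipsoid has two pencils of degree $3$, and $\sigma$ exchanges them. The real problem has been studied in \cite{GrH}, \cite{Ch}, \cite{CM} and \cite{CH}, among other places. The Riemann--Roch theorem gives real series of degree about $g$. Coppens and Martens \cite{CM} obtained the complex bound for pencils on curves with real points when $g=2^n-2$, the genera in which a general curve has an odd number of minimal pencils. We know of no earlier bound for all real curves which is asymptotic to the complex one, even for $r=1$. We prove such a bound for every $r$: passing from $\C$ to $\R$ costs at most $O_r(\log g)$ in the degree.

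As in \cite{Ke} and \cite{KL}, we look for a point at which a map of vector bundles drops rank. The bundles are now real, and cohomology modulo $2$ only sees the parity of certain multinomial coefficients. We use instead Euler classes in Morava $E$-theory, and read them in Drinfeld's ring of level structures \cite{Dr}. In this ring $2$ is not zero, but vanishes to a finite order. Each factor $2$ in a multinomial coefficient therefore costs only a bounded amount in the degree, and there are $O_r(\log g)$ such factors. The idea of using generalized Euler classes on products of real projective spaces comes from the non-immersion theorems of Astey \cite{As} and Davis \cite{Da}, and for $r=1$ our obstruction is essentially theirs. The link between $E$-theory and level structures is developed in \cite{HKR} and \cite{GS}.

Our main result is Theorem \ref{thm:main}. It also allows one to prescribe the ovals on which the divisor has odd degree. If there are $w$ of them, then the degree which guarantees existence is $\frac{rg+w}{r+1}+O_r(\log g)$, and the leading term is optimal for every topological type. The closest result which involves the ovals is due to Gabard \cite{Ga}, who improved a theorem of Ahlfors. He showed that if $\fix(\sigma)$ separates $S$ and has $o$ components, then some function of degree at most $\frac{g+o+1}{2}$ is real exactly on the ovals.

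In Section 4 we give a sharper estimate for pencils, and we deduce that a general curve with real points has real models of degree $\frac{2g}{3}+O(\log g)$ in the plane and $\frac{3g}{4}+O(\log g)$ in space. An example shows that the exact complex bound fails in every genus divisible by $4$.

\section{Preliminaries}

Throughout, $(S,\sigma)$ is a real Riemann surface of genus $g\geq2$. Its topological type is the class of $\sigma$ up to conjugation by homeomorphisms. We need the following classical description of $\sigma$ (see \cite[Section 2]{CP} or \cite{Na}).

\begin{proposition}\label{prop:halves}
There are disjoint $\sigma$-invariant simple closed curves $\beta_1,\dots,\beta_b$ which cut $S$ into two connected halves $S_1$ and $\sigma(S_1)$. All the ovals are among these curves. If $S_1$ has genus $g_1$, then $g=2g_1+b-1$.
\end{proposition}

\begin{definition}
A divisor is real if it is $\sigma$-invariant, and a meromorphic function $f$ is real if $f\circ\sigma=\bar f$. A real divisor is odd on an oval if the sum of its multiplicities along that oval is odd. The real gonality of $(S,\sigma)$ is the least degree of a non-constant real function.
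\end{definition}

If $D$ is real, the real functions in $H^0(D)$ form a real vector space of dimension $h^0(D)$. The number of ovals on which $D$ is odd has the parity of $\deg D$. The divisor of a real function is odd on no oval, because a function changes sign an even number of times along a circle.

We recall the complex theory. Let $G^r_d(S)$ be the variety of linear series of degree $d$ and dimension $r$ on $S$.

\begin{proposition}\label{prop:complex}
Let $r\geq1$ and $d$ be given. The following holds for all $S$ outside a proper algebraic subset of the moduli space $\M_g$. If $d<\frac{rg}{r+1}+r$, then $G^r_d(S)$ is empty \cite{GH}. If $d>\frac{rg}{r+1}+r$, then $G^r_d(S)$ is smooth \cite{Gi} and irreducible \cite{FL}. In this case its general member has no base points, maps $S$ birationally onto a nodal curve if $r=2$, and embeds $S$ if $r\geq3$ \cite{EH}.
\end{proposition}

The real surfaces of a given topological type come from a totally real submanifold of Teichm\"uller space of dimension $3g-3$. They are therefore not all contained in a proper algebraic subset of $\M_g$.

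Lower bounds will come from degenerations. Let $Y$ be a geometrically integral real projective curve of arithmetic genus $g$ whose singularities are nodes and ordinary cusps. Deformations of $Y$ are unobstructed, and its singularities can be smoothed independently. Hence $Y$ is the fibre at $\tau=0$ of a real projective family whose fibres $Y_\tau$ are smooth for small $\tau>0$. We can require that each solitary node $x^2+y^2=0$ opens into a small oval $x^2+y^2=\tau$.

\begin{proposition}\label{prop:limit}
Suppose that, for a sequence $\tau\to0$, the curve $Y_\tau$ has a real divisor $D_\tau$ of degree $d$ with $h^0(D_\tau)\geq r+1$. Then there is an invariant set $\Sigma$ of singular points such that the normalization of $Y$ at $\Sigma$ has a real line bundle of degree $d-|\Sigma|$ with $h^0\geq r+1$. If the $D_\tau$ are odd on the small oval of a solitary node, then this node belongs to $\Sigma$.
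\end{proposition}

\begin{proof}
We may take $D_\tau$ effective. In the relative Hilbert scheme, a subsequence converges to a real subscheme of $Y$ of length $d$, with ideal sheaf $\II$. The sheaf $\II^\vee$ is torsion free of rank one. By Serre duality and semicontinuity it has Euler characteristic $d+1-g$ and at least $r+1$ independent sections. Let $\Sigma$ be the set where it is not invertible. As the singularities are nodes and cusps, $\II^\vee$ is the direct image of a line bundle on the normalization at $\Sigma$, and this bundle has degree $d-|\Sigma|$.

At a solitary node outside $\Sigma$, the ideal $\II$ has a single real generator. By Nakayama's lemma the same is true of the universal ideal sheaf near that point. For small $\tau$, the divisor $D_\tau$ is then cut out along the small oval by a real function, so it is not odd there.
\end{proof}

We now turn to the topological tool. Fix $n\geq2$. Let $W$ be the ring of Witt vectors of $\overline\F_2$. It is a complete discrete valuation ring of characteristic zero with uniformizer $2$, and we denote its valuation by $\nu$. The next proposition lists standard properties of Morava $E$-theory of height $n$ at the prime $2$ (see \cite{LT} for the formal group, and \cite[Section 5]{HKR}).

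\begin{proposition}\label{prop:E}
There is a multiplicative $2$-periodic cohomology theory $E$, with coefficients $E^0=W[[u_1,\dots,u_{n-1}]]$ and $E^1=0$, which has the following properties.
\begin{enumerate}
\item Complex vector bundles have Thom classes, and Euler classes $e(\cdot)$ of degree $0$. The Euler class is multiplicative, and it is zero if the bundle has a nowhere vanishing section.
\item For line bundles, $e(\xi\otimes\xi')=e(\xi)+_Fe(\xi')$, where $F$ is the universal deformation of a formal group law of height $n$ over $\overline\F_2$. The series $t+_Ft$ is a unit multiple of a Weierstrass polynomial $\Psi(t)$ of degree $2^n$.
\item For $G=(\Z/2)^n$ one has $E^1(BG)=0$, and $E^0(BG)$ is the ring
$$R=E^0[x_1,\dots,x_n]/(\Psi(x_1),\dots,\Psi(x_n)),$$
where $x_i$ is the Euler class of the complex sign character of the $i$-th factor.
\end{enumerate}
\end{proposition}

For $J\subset\{1,\dots,n\}$, let $x_J\in R$ be the sum of the $x_i$, $i\in J$, for the law $+_F$. Put
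$$\varepsilon=\prod_{J\neq\emptyset}x_J,\qquad \Delta=\prod_{|J|=2}x_J,\qquad s=2^n-1.$$
Let $\Lambda$ be the quotient of $R$ by the coefficients of the polynomial $\Psi(t)-\prod_J(t-x_J)$. This is the ring of full level $2$ structures on $F$, and the following is due to Drinfeld \cite[Proposition 4.3]{Dr}.

\begin{proposition}\label{prop:drinfeld}
The ring $\Lambda$ is a complete regular local ring of dimension $n$ with residue field $\overline\F_2$, and $x_1,\dots,x_n$ generate its maximal ideal.
\end{proposition}

Write $x+_Fy\equiv x+\omega(x)y$ modulo $y^2$, so that $\omega(0)=1$. We shall use the elements
$$z_i=\frac{x_i}{\omega(x_i)},\qquad \theta=\sum_{i=1}^n\prod_{j\neq i}z_j,$$
and the ideals $\mathfrak{a}_N=(z_1^N,\dots,z_n^N)$ of $\Lambda$. The $z_i$ also generate the maximal ideal $\mathfrak m$ of $\Lambda$. Thus $\Lambda$ is a quotient of a power series ring $W[[z]]=W[[z_1,\dots,z_n]]$, whose variables we denote by the same letters. For a Laurent series in these variables, $\res$ is the coefficient of $(z_1\cdots z_n)^{-1}$.

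\begin{proposition}\label{prop:ring}
The following statements hold.
\begin{enumerate}
\item The element $\varepsilon$ annihilates the kernel of $R\to\Lambda$.
\item In $\Lambda$, the number $2$ is a unit multiple of $\varepsilon$. It is the image of a series $h\in W[[z]]$ which has no terms of degree less than $s$, and whose part of degree $s$ is not divisible by $2$.
\item Let $h$ be any such series, and let $\Phi=\sum_{k\geq0}2^{-k-1}h^k\in W[\frac12][[z]]$. If the image of $Q\in W[[z]]$ lies in $\mathfrak a_N$, then
$$\res\frac{\Phi\,Q}{(z_1\cdots z_n)^{N}}\in W.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of $E^0$. It has characteristic zero, so the roots of $\Psi$ in $\Omega$ are distinct. Under $+_F$ they form an $\F_2$-vector space of dimension $n$. Since $R$ is free over $E^0$, an element of $R$ is zero if it is killed by every $E^0$-algebra map $R\to\Omega$. Such a map sends the $x_i$ to roots of $\Psi$. If these roots are linearly dependent, the map kills $\varepsilon$. If not, the $x_J$ are sent to all the roots, and the map factors through $\Lambda$. This proves (1).

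Comparing the coefficients of $t$ in $t+_Ft$ and in $\prod_J(t-x_J)$ shows that $2$ is a unit multiple of $\varepsilon$ in $\Lambda$. Each of the $s$ factors of $\varepsilon$ lies in $\mathfrak m\setminus\mathfrak m^2$, so $2\in\mathfrak m^s\setminus\mathfrak m^{s+1}$ by regularity. Hence $2$ is a form of degree $s$ in the $z_i$, with coefficients in $\Lambda$ of which at least one is a unit. Lifting the coefficients gives $h$.

The ring $W[[z]]/(2-h)$ is regular of dimension $n$. It is thus a domain, and its surjection onto $\Lambda$ is an isomorphism. In (3) we can therefore write $Q=(2-h)Q_0+\sum_iz_i^NQ_i$ in $W[[z]]$. We have $\Phi\cdot(2-h)=1$, and the terms $z_i^NQ_i$ do not contribute to the residue. So the residue is a coefficient of $Q_0$.
\end{proof}

\section{Real linear series of low degree}

In this section we prove the existence theorem. We first construct a family of real divisors, then compute an obstruction to all of them having few sections, and then show that the obstruction is not zero.

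For $p\geq0$, let $T_p$ be a product of $p$ two-dimensional tori. Let $M_j$ be the pull-back to $T_p$ of a complex line bundle of degree $\pm1$ on the $j$-th factor. The first lemma shows that all topological types of involution lead to the same bundles.

\begin{lemma}\label{lemma:family}
Let $I$ be a set of $w\geq0$ ovals, and let $d=w+2a+2$ with $a\geq0$ an integer. There are integers $p,c\geq0$, real divisors $D_t$ $(t\in T_p)$ of degree $d$ which are odd exactly on the ovals of $I$, and an $\R$-linear map of vector bundles
\begin{equation}\label{eq:phi}
\varphi:T_p\times\R^{2a+2c+2}\longrightarrow M_1\oplus\dots\oplus M_p\oplus\C^c
\end{equation}
such that $h^0(D_t)\geq\dim_\R\ker\varphi_t$ for all $t$. Moreover $|2p-(g-w)|\leq1$, and $p=\lfloor g/2\rfloor$ if $w=0$.
\end{lemma}

\begin{proof}
Take the curves $\beta_i$ and the half $S_1$ of Proposition \ref{prop:halves}. In the interior of $S_1$ choose $g_1$ mutually disjoint pairs $(\gamma_j,\gamma_j')$ of simple closed curves, where $\gamma_j$ and $\gamma_j'$ meet transversally in one point. Consider the real effective divisors $Z$ which consist of
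\begin{itemize}
\item one point on each oval not in $I$;
\item a pair $x+\sigma x$ on each $\beta_i$ which is not an oval;
\item for each $j$, four points $x+y+\sigma x+\sigma y$ with $x\in\gamma_j$ and $y\in\gamma_j'$.
\end{itemize}
They are parametrized by a product of $b-w$ circles and $g_1$ two-dimensional tori. Let $\delta$ be their degree. The number $d+\delta$ has the parity of the number of ovals, so there is a real divisor $A$ of degree $d+\delta$ which is odd on every oval. The divisors $A-Z$ have degree $d$ and are odd exactly on $I$.

The spaces of real sections of $\OO(A)|_Z$ form a real vector bundle $\mathcal V$ of rank $\delta$ over the parameter space. Let $V$ be the space of real functions in $H^0(A)$. Restriction to $Z$ defines a bundle map $V\to\mathcal V$, whose kernel at $Z$ has dimension $h^0(A-Z)$. The bundle $\mathcal V$ has one summand for each piece of $Z$ in the list above, and we identify these summands.

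An oval contributes a M\"obius bundle, because $A$ is odd on it. A curve $\beta_i$ without fixed points contributes a plane bundle over the circle $\beta_i/\sigma$, whose fibre at $x+\sigma x$ is identified with the fibre of $\OO(A)$ at $x$. The fibres at $x$ and $\sigma x$ are glued by an antilinear map. This plane bundle is thus not orientable, and it is the sum of a M\"obius bundle and a trivial line.

A pair $(\gamma_j,\gamma_j')$ contributes the real bundle underlying the complex bundle $H^0(\OO(A)|_{x+y})$ over $\gamma_j\times\gamma_j'$. The latter is an extension of $\OO(A)|_x$ by $\OO(A-x)|_y$. Complex line bundles pulled back from a circle are trivial, and $\gamma_j\times\gamma_j'$ meets the diagonal of $S\times S$ transversally in one point. So this summand is the sum of $\C$ and a complex line bundle of degree $\pm1$.

Next we trade the M\"obius bundles for complex line bundles. For a map $u$ from a torus to $\R/\Z$, let $L_u$ be the pull-back of the M\"obius bundle. On a two-dimensional torus with coordinates $\lambda,\mu$, let $M$ be a complex line bundle of degree $1$. The real bundles $L_\lambda\oplus L_\mu\oplus L_{\lambda+\mu}$ and $M\oplus\R$ are orientable of rank three, and both have non-zero second Stiefel--Whitney class. Hence they are isomorphic. Pull them back to a larger torus and tensor with any $L_u$. The bundle $L_u\otimes\C$ is trivial, so we obtain
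$$L_{u+\lambda}\oplus L_{u+\mu}\oplus L_{u+\lambda+\mu}\cong M\oplus L_u.$$
Start with the constant map $u=0$ and use this identity $q$ times, each time with new coordinates $\lambda,\mu$. We get maps $v_1,\dots,v_{2q+1}:T_q\to\R/\Z$ such that
$$L_{v_1}\oplus\dots\oplus L_{v_{2q+1}}\cong M_1\oplus\dots\oplus M_q\oplus\R.$$

If $b>w$, put $q=\lfloor(b-w-1)/2\rfloor$, use the $v_i$ as the parameters on $2q+1$ of our circles, and keep the remaining circle parameter constant if there is one. If $b=w$, put $q=0$. With $p=g_1+q$, this gives a family $D_t=A-Z_t$ over $T_p$, for which
$$\mathcal V\cong M_1\oplus\dots\oplus M_p\oplus\R^{\delta-2p}.$$
The assertions about $p$ follow from $g=2g_1+b-1$ and $b\geq1$. By the Riemann--Roch theorem,
$$\dim V\geq d+\delta+1-g\geq(2a+2)+(\delta-2p).$$
If $\delta-2p$ is odd, add a trivial line to both $V$ and $\mathcal V$, with the identity map between the two lines. The trivial summand of $\mathcal V$ is now of the form $\C^c$. Restricting to a subspace of dimension $2a+2c+2$ of the source gives $\varphi$.
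\end{proof}

\begin{lemma}\label{lemma:euler}
Let $n\geq2$. Suppose that there is an $\R$-linear bundle map as in \eqref{eq:phi} all of whose kernels have dimension less than $n$. Then, in $\Lambda$,
$$2^{\lfloor(n-1)/2\rfloor}\,\Delta\,\theta^p\in\mathfrak a_{a+1}.$$
\end{lemma}

\begin{proof}
Put $N=a+c+1$, and let $P$ be the space of lines in $\R^{2N}$. Denote the target of $\varphi$ by $\mathcal V$. Over $P^n\times T_p$ consider the complex vector bundle whose fibre at $(\ell_1,\dots,\ell_n,t)$ is
$$\bigoplus_i\Hom_\R(\ell_i,\mathcal V_t)\ \oplus\ \bigoplus_{i<j}\Hom_\R(\ell_i\otimes\ell_j,\C).$$
The restrictions of $\varphi_t$ and of the Euclidean inner product define a section. At a zero of this section, the $\ell_i$ would be $n$ orthogonal lines in $\ker\varphi_t$. There is no such point, so the Euler class vanishes.

The Euler class of $\Hom_\R(\ell_i,\C)$ is the image of $x_i$ under the restriction map $R\to E^0(P^n)$. With $y_j=e(M_j)$, we thus have
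\begin{equation}\label{eq:euler}
\Delta\cdot(x_1\cdots x_n)^c\cdot\prod_{j=1}^p\prod_{i=1}^n(x_i+_Fy_j)=0
\end{equation}
in $E^0(P^n\times T_p)$. The class $y_j$ comes from a generator on the top cell of the $j$-th torus, and a torus is stably a wedge of spheres. Hence $y_j^2=0$, and the square-free monomials in the $y_j$ are linearly independent over $E^0(P^n)$. Furthermore
$$\prod_i(x_i+_Fy_j)=\prod_ix_i+y_j\,\theta\prod_i\omega(x_i).$$
Taking the coefficient of $y_1\cdots y_p$ in \eqref{eq:euler}, we see that the element
$$f=\Delta\,(x_1\cdots x_n)^c\,\theta^p$$
of $R$ restricts to zero on $P^n$.

We have to control the kernel of this restriction. Let $G$ act on $U_i=\C^N$ by the sign of its $i$-th factor. Then $P^n$ is the quotient of the product of the unit spheres $S(U_i)$ by a free action of $G$. Smash together the $n$ cofibre sequences $S(U_i)_+\to S^0\to S^{U_i}$. This presents the product of spheres, stably, as the total fibre of a cube whose vertices are the representation spheres of the sums $\bigoplus_{i\in J}U_i$. Filter the cube by $|J|$ and take Borel cohomology. We obtain a spectral sequence of $R$-modules, with columns $0,\dots,n$, which converges to $E^*(P^n)$. By the Thom isomorphism its first page is the Koszul complex of $x_1^N,\dots,x_n^N$ over $E^*(BG)$. Write $H_j$ for the Koszul homology over $R$. The edge map
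$$H_0=R/(x_1^N,\dots,x_n^N)\longrightarrow E^0(P^n)$$
is the restriction. Its kernel is filtered by the images of the differentials $d_j$ which start in column $j$, for $2\leq j\leq n$. The differential $d_j$ changes the degree in $E^*(BG)$ by $j-1$, so it is zero when $j$ is even. The filtration therefore has at most $\lfloor(n-1)/2\rfloor$ non-zero steps, each of which is a subquotient of some $H_j$ with $j>0$.

By Proposition \ref{prop:ring}(1), multiplication by $\varepsilon$ on $R$ factors through the $R$-module $\Lambda$. By Proposition \ref{prop:drinfeld}, the sequence $x_1^N,\dots,x_n^N$ is regular on $\Lambda$, so its higher Koszul homology over $\Lambda$ vanishes. It follows that $\varepsilon H_j=0$ for $j>0$. Consequently
$$\varepsilon^{\lfloor(n-1)/2\rfloor}f\in(x_1^N,\dots,x_n^N).$$
Now pass to $\Lambda$, where $\varepsilon$ and $x_i$ are unit multiples of $2$ and $z_i$. Since the $z_i$ form a regular system of parameters, an element whose product with $(z_1\cdots z_n)^c$ lies in $\mathfrak a_N$ belongs to $\mathfrak a_{N-c}$. The lemma follows.
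\end{proof}

\begin{lemma}\label{lemma:algebra}
Let $p,j\geq0$ and $k\geq1$, and suppose that $a\geq p-\lfloor p/n\rfloor+sk$. If $2^j\theta^p\in\mathfrak a_{a+1}$, then
$$k<j+(n-1)\lfloor\log_2(p+sk)\rfloor.$$
\end{lemma}

\begin{proof}
Take $h$ and $\Phi$ as in Proposition \ref{prop:ring}, and put $\eta=\theta^p/(z_1\cdots z_n)^{a+1}$. The hypothesis gives
\begin{equation}\label{eq:integral}
2^j\res(\Phi\,Q\,\eta)\in W\qquad\text{for all }Q\in\Z[z].
\end{equation}
We shall choose $Q$ so as to isolate one coefficient of $\Phi$ which has a large denominator.

Let $h_s$ be the part of $h$ of degree $s$. The part of $\Phi$ of degree $sk$ is congruent to $2^{-k-1}h_s^k$ modulo $2^{-k}W[z]$, and $h_s^k$ is not divisible by $2$. So there is a multi-index $\kappa$ with $|\kappa|=sk$ such that the coefficient $\Phi_\kappa$ of $z^\kappa$ has valuation $-k-1$.

Write $p=p_1+\dots+p_n$ with all $p_i\geq\lfloor p/n\rfloor$. Put
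$$L=p+sk,\qquad m_i=p_i+\kappa_i,\qquad \mu_i=L-m_i.$$
Then $\sum m_i=L$ and $\mu_i+\kappa_i\leq a$. The Laurent polynomial
$$\zeta=\frac{\theta^{L}}{z_1^{\mu_1+1}\cdots z_n^{\mu_n+1}}$$
is homogeneous of degree $-n$, and its residue is the multinomial coefficient $B=L!/(m_1!\cdots m_n!)$.

Let $\partial^{[\kappa]}=\partial^\kappa/\kappa!$ be the divided derivative. It preserves integer Laurent polynomials, and it satisfies the Leibniz rule with all coefficients equal to $1$. When it is applied to $\zeta$, at most $sk$ of the factors $\theta$ are differentiated in each term, and the order of the pole along $z_i$ increases by at most $\kappa_i$. Hence $\partial^{[\kappa]}\zeta=Q\eta$ for some $Q\in\Z[z]$. The residue of a partial derivative is zero, so we can integrate by parts:
$$\res(\Phi\,Q\,\eta)=\pm\res\big(\zeta\,\partial^{[\kappa]}\Phi\big)=\pm B\,\Phi_\kappa.$$
The last equality holds because $\zeta$ has degree $-n$, so that only the constant term of $\partial^{[\kappa]}\Phi$ contributes.

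By \eqref{eq:integral} we get $j+\nu(B)-k-1\geq0$. On the other hand, Legendre's formula gives
$$\nu(B)=\sum_{l\geq1}\Big(\lfloor L/2^l\rfloor-\sum_i\lfloor m_i/2^l\rfloor\Big)\leq(n-1)\lfloor\log_2L\rfloor,$$
and the lemma is proved.
\end{proof}

These lemmas combine to give the existence theorem.

\begin{theorem}\label{thm:main}
Let $(S,\sigma)$ be a real Riemann surface of genus $g\geq2$, let $I$ be a set of $w\geq0$ ovals, and let $r\geq1$. If $d\equiv w\pmod2$ and
\begin{equation}\label{eq:bound}
d\geq\frac{rg+w}{r+1}+2^{r+2}\,r\log_2(4g),
\end{equation}
then there is a real divisor $D$ of degree $d$, odd exactly on the ovals of $I$, with $h^0(D)\geq r+1$.

Conversely, the complex structure of $S$ can be changed, keeping $\sigma$ anticonformal, so that every real divisor which is odd on the ovals of $I$ and has $h^0\geq r+1$ has degree at least $\frac{rg+w}{r+1}$.
\end{theorem}

\begin{proof}
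We start with existence. Put
$$n=r+1,\qquad s=2^n-1,\qquad k=r(\lfloor\log_2g\rfloor+2),$$
so that $k\geq3$. Inequality \eqref{eq:bound} implies
\begin{equation}\label{eq:bound2}
d\geq\frac{rg+w}{n}+2(s+1)k.
\end{equation}
If $sk\geq g$, then $d\geq g+r$. By the Riemann--Roch theorem, any real divisor with the required degree and parities then has $h^0\geq r+1$. So assume that $sk<g$.

Write $d=w+2a+2$ and apply Lemma \ref{lemma:family}. Note that $a\geq0$ by \eqref{eq:bound2}, since $w\leq g+1$. From \eqref{eq:bound2} and $g-w\geq2p-1$ we get
$$a\geq\frac{r(2p-1)}{2n}+sk+k-1\geq\frac{rp}{n}+sk+1\geq p-\lfloor p/n\rfloor+sk.$$
Suppose that $h^0(D_t)\leq r$ for all $t$. Then Lemma \ref{lemma:euler} applies. In $\Lambda$ the element $\Delta$ divides $\varepsilon$, and hence divides $2$. Therefore $2^{\lfloor r/2\rfloor+1}\theta^p\in\mathfrak a_{a+1}$. As $p+sk<2g$, Lemma \ref{lemma:algebra} gives
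$$k<\lfloor r/2\rfloor+1+r(\lfloor\log_2g\rfloor+1)\leq k.$$
This is a contradiction, so one of the $D_t$ is the required divisor.

We now prove the converse. With $b$ as in Proposition \ref{prop:halves}, let $I'=I$ if $w<b$, and let $I'$ be $I$ with one oval removed if $w=b$. Put $w'=|I'|$. Cut $S$ along the ovals of $I'$ and collapse each new boundary circle to a point. The resulting surface $\tilde S$ is connected, because the two halves of $S$ are still joined along some $\beta_i$. It has genus $g-w'$, and it inherits an involution which exchanges the $2w'$ new points in pairs. Give it a complex structure for which this involution is anticonformal, and for which every divisor with $h^0\geq r+1$ has degree at least $\frac{r(g-w')}{r+1}+r$. This is possible by Proposition \ref{prop:complex} and the observation which follows it. In genus $0$ or $1$ the last condition is automatic.

Identifying the paired points produces a real curve $Y$ with $w'$ solitary nodes. Open each node into a small oval. The smooth curves $Y_\tau$ are then equivariantly homeomorphic to $S$, with the small ovals corresponding to $I'$. Suppose that no $Y_\tau$ has the required property. Then, for one value $d<\frac{rg+w}{r+1}$ and a sequence $\tau\to0$, there are real divisors of degree $d$ with $h^0\geq r+1$ which are odd on all the small ovals. By Proposition \ref{prop:limit}, the surface $\tilde S$ has a line bundle of degree $d-w'$ with $h^0\geq r+1$. Hence
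$$d\geq w'+\frac{r(g-w')}{r+1}+r=\frac{rg+w'}{r+1}+r>\frac{rg+w}{r+1},$$
which is again a contradiction.
\end{proof}

Taking $I=\emptyset$ gives the comparison with the complex theory.

\begin{corollary}\label{cor:main}
Let $d_r(S,\sigma)$ be the least degree of a real divisor with $h^0\geq r+1$. For every topological type of genus $g\geq2$, the maximum of $d_r$ over the real surfaces of that type satisfies
$$\frac{rg}{r+1}+r\leq\max d_r(S,\sigma)\leq\frac{rg}{r+1}+2^{r+2}\,r\log_2(4g)+2.$$
\end{corollary}

\begin{proof}
For the upper bound, take the least even $d$ which satisfies \eqref{eq:bound} with $w=0$. The lower bound follows from Proposition \ref{prop:complex}.
\end{proof}

\begin{remark}
Let $\rho=g-(r+1)(g-d+r)$ be the Brill--Noether number. Over $\C$, existence on every curve is decided by the sign of $\rho$. The theorem says that over $\R$ it is decided by the sign of $\rho-w$, outside a window of width $O_r(\log g)$.
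\end{remark}

\section{Further consequences of the existence theorem}

For pencils the residues of the previous section can be evaluated more exactly. Let $\alpha(m)$ be the number of ones in the binary expansion of $m$. The way in which it enters the next statement is modelled on the non-immersion theorem of Davis \cite{Da}.

\begin{proposition}\label{prop:gonality}
If $m\geq1$ and $2\leq g<4m-2\alpha(m)$, then every real Riemann surface of genus $g$ has real gonality at most $2m+2\alpha(m)+2$. In particular, the real gonality is always at most
$$\frac g2+3\log_2g+4.$$
\end{proposition}

\begin{proof}
Take $n=2$, so that $\theta=z_1+z_2$. In $\Lambda$ we have $\Delta=x_1+_Fx_2=x_1-_Fx_2$. This is a unit multiple of $x_1-x_2$, and hence of $z_1-z_2$. Thus $2$ is a unit multiple of $z_1z_2(z_1-z_2)$, and so $\theta=(z_1-z_2)+2z_2$ is also a unit multiple of $z_1-z_2$. In Proposition \ref{prop:ring} we can therefore take $h=u\,z_1z_2\theta$, where $u$ is a unit of $W[[z]]$.

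Put $a=m+\alpha(m)$ and $L=2m-\alpha(m)$, so that $\lfloor g/2\rfloor+1\leq L$. Suppose that the real gonality exceeds $2a+2$. Lemmas \ref{lemma:family} and \ref{lemma:euler}, with $w=0$, give $\Delta\theta^{\lfloor g/2\rfloor}\in\mathfrak a_{a+1}$. Hence $\theta^L\in\mathfrak a_{a+1}$. For $k\geq0$ and a multi-index $\kappa$, define
$$C(k,\kappa)=2^{-k-1}\res\frac{z^\kappa(z_1z_2)^k\theta^{L+k}}{(z_1z_2)^{a+1}}.$$
This number is zero unless $|\kappa|+3k+L=2a$. Write $u^l=\sum_{\kappa'}u_{l,\kappa'}z^{\kappa'}$. Proposition \ref{prop:ring}(3), applied to $z^\kappa\theta^L$, says that
$$\sum_{l\geq0}\sum_{\kappa'}u_{l,\kappa'}\,C(l,\kappa+\kappa')\in W.$$
When $|\kappa|+3k+L=2a$, the terms with $l>k$ vanish, and the only term with $l=k$ is $u(0)^kC(k,\kappa)$. By induction on $k$, all the $C(k,\kappa)$ lie in $W$. But
$$C(\alpha(m),0)=2^{-\alpha(m)-1}\binom{2m}{m},$$
and $\binom{2m}{m}$ has valuation exactly $\alpha(m)$. This contradiction proves the first assertion.

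For the second, let $m$ be the least positive integer with $g<4m-2\alpha(m)$. Then $4(m-1)-2\alpha(m-1)\leq g$, so the real gonality is at most $\frac g2+4+\alpha(m-1)+2\alpha(m)$. We also have $m\leq\frac g2+1$. If $g\geq4$, it follows that $\alpha(m-1)$ and $\alpha(m)$ are at most $\log_2(m+1)\leq\log_2g$. If $g$ is $2$ or $3$, then $m=2$ and both are equal to $1$.
\end{proof}

We return to the question of real equations.

\begin{proposition}\label{prop:models}
Let $r\geq2$ and $d\geq\frac{rg+1}{r+1}+2^{r+2}r\log_2(4g)$. There is a proper algebraic subset of $\M_g$ outside which the following holds. If $\sigma$ is an anticonformal involution of $S$ with fixed points, then $(S,\sigma)$ is the normalization of a real nodal plane curve of degree $d$ if $r=2$, and it is isomorphic to a smooth real curve of degree $d$ in $\PP^r$ if $r\geq3$.
\end{proposition}

\begin{proof}
Take the subset given by Proposition \ref{prop:complex}. The variety $G^r_d(S)$ is then smooth, irreducible and defined over $\R$. By Theorem \ref{thm:main}, with $w$ equal to $0$ or $1$ according to the parity of $d$, it has a real point. Its real points are therefore Zariski dense, and one of them has the properties of the general member. Since $\sigma$ has a fixed point, an invariant linear series is given by real functions \cite{GrH}.
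\end{proof}

\begin{example}
Let $g=2l$ with $l\geq2$ even. We construct surfaces of genus $g$ with real points whose real gonality exceeds the complex bound $l+1$. The calculation on $\PP^1$ follows an idea of Eremenko and Gabrielov \cite{EG}, and the use of cuspidal curves follows \cite{EH}.

Give $\PP^1$ the involution $t\mapsto1/\bar t$. The Wronskian of a pencil of degree $l+1$ has a divisor of degree $g$. We claim that for an invariant pencil this divisor cannot be
$$(l-1)[0]+(l-1)[\infty]+[1]+[-1].$$
Base points count twice in the Wronskian, so they could only lie at $0$ and $\infty$, with equal multiplicities. After removing them we would have a function of degree $j+1$, with local degree $j$ at both $0$ and $\infty$, and with critical points at $\pm1$. Here $j\equiv l\pmod 2$, so $j\geq2$, and the values at $0$ and $\infty$ are different. Up to a M\"obius transformation the function is $t^j(t-\lambda)/(t-\mu)$, and invariance gives $\mu=1/\bar\lambda$. Its critical points in $\C^*$ are the roots of
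$$jt^2-\big((j-1)\lambda+(j+1)\mu\big)t+j\lambda\mu.$$
Their sum is zero only if $(j-1)|\lambda|^2+j+1=0$, which is impossible. This proves the claim.

The invariant pencils form a compact set. Hence the claim also holds for a nearby invariant divisor which consists of $g$ distinct points. Let $Y$ be the real rational curve with ordinary cusps at these points. Its smoothings $Y_\tau$ have real points. Suppose that, for arbitrarily small $\tau$, they have a real divisor of degree $l+1$ with $h^0\geq2$. Proposition \ref{prop:limit} then gives an invariant pencil of degree $l+1-|\Sigma|$ on $\PP^1$, whose Wronskian vanishes at the $g-|\Sigma|$ remaining cusps. This Wronskian has degree $g-2|\Sigma|$. So $\Sigma$ is empty and the Wronskian has exactly the excluded divisor, a contradiction.
\end{example}

The example shows that the error term in Proposition \ref{prop:gonality} cannot be removed altogether. On the other hand, the proposition gives a bounded error along any sequence of genera for which $\alpha(m)$ stays bounded and $g=4m-O(1)$. The genera $2^n-2$ of \cite{CM} form one such sequence. We do not know whether the difference between the largest real gonality in genus $g$ and $g/2$ is unbounded. Nor do we know whether the constant in \eqref{eq:bound}, which grows exponentially with $r$, can be made polynomial.

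\begin{thebibliography}{99}

\bibitem{As} L. Astey. Geometric dimension of bundles over real projective spaces. \emph{Quart. J. Math. Oxford} 31 (1980), 139--155.

\bibitem{Ch} S. Chaudhary. \emph{The Brill--Noether theorem for real algebraic curves}. Ph.D. thesis, Duke University, 1995.

\bibitem{CH} M. Coppens and J. Huisman. Pencils on real curves. \emph{Math. Nachr.} 286 (2013), 799--816.

\bibitem{CM} M. Coppens and G. Martens. Linear pencils on real algebraic curves. \emph{J. Pure Appl. Algebra} 214 (2010), 841--849.

\bibitem{CP} A. F. Costa and H. Parlier. A geometric characterization of orientation-reversing involutions. \emph{J. London Math. Soc.} 77 (2008), 287--298.

\bibitem{Da} D. M. Davis. A strong non-immersion theorem for real projective spaces. \emph{Ann. of Math.} 120 (1984), 517--528.

\bibitem{Dr} V. G. Drinfeld. Elliptic modules. \emph{Math. USSR-Sb.} 23 (1974), 561--592.

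\bibitem{EH} D. Eisenbud and J. Harris. Divisors on general curves and cuspidal rational curves. \emph{Invent. Math.} 74 (1983), 371--418.

\bibitem{EG} A. Eremenko and A. Gabrielov. Pole placement by static output feedback for generic linear systems. \emph{SIAM J. Control Optim.} 41 (2002), 303--312.

\bibitem{FL} W. Fulton and R. Lazarsfeld. On the connectedness of degeneracy loci and special divisors. \emph{Acta Math.} 146 (1981), 271--283.

\bibitem{Ga} A. Gabard. Sur la repr\'esentation conforme des surfaces de Riemann \`a bord et une caract\'erisation des courbes s\'eparantes. \emph{Comment. Math. Helv.} 81 (2006), 945--964.

\bibitem{Gi} D. Gieseker. Stable curves and special divisors: Petri's conjecture. \emph{Invent. Math.} 66 (1982), 251--275.

\bibitem{GS} J. P. C. Greenlees and N. P. Strickland. Varieties and local cohomology for chromatic group cohomology rings. \emph{Topology} 38 (1999), 1093--1139.

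\bibitem{GH} P. Griffiths and J. Harris. On the variety of special linear systems on a general algebraic curve. \emph{Duke Math. J.} 47 (1980), 233--272.

\bibitem{GrH} B. H. Gross and J. Harris. Real algebraic curves. \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 157--182.

\bibitem{HKR} M. J. Hopkins, N. J. Kuhn and D. C. Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13 (2000), 553--594.

\bibitem{Ke} G. Kempf. \emph{Schubert methods with an application to algebraic curves}. Mathematisch Centrum, Amsterdam, 1971.

\bibitem{KL} S. L. Kleiman and D. Laksov. On the existence of special divisors. \emph{Amer. J. Math.} 94 (1972), 431--436.

\bibitem{LT} J. Lubin and J. Tate. Formal moduli for one-parameter formal Lie groups. \emph{Bull. Soc. Math. France} 94 (1966), 49--59.

\bibitem{Na} S. M. Natanzon. \emph{Moduli of Riemann surfaces, real algebraic curves, and their superanalogs}. Transl. Math. Monogr. 225, Amer. Math. Soc., 2004.

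\end{thebibliography}
\end{document}
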